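\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{prop}[subsection]{Proposition}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem*{firstthm}{Theorem 1}
\newtheorem*{secondthm}{Theorem 2}
\newtheorem*{thirdthm}{Theorem 3}
\numberwithin{equation}{section}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\PMod}{\mathrm{PMod}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\title{Superrigidity of Surface Braid Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study homomorphisms from subgroups of finite index in the braid groups of a closed surface of genus at least $2$ to the mapping class group of an arbitrary surface. If the image contains two independent pseudo-Anosov classes then, up to finite index, the homomorphism either factors through a Fuchsian group or extends to the mapping class group of the punctured source surface. In genus at least $8$, we deduce that every irreducible embedding is obtained by lifting braids to a branched covering. No restriction is placed on the size of the target surface.
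\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Let $S$ be a closed connected oriented surface of genus $g \geq 2$. Let $P$ be a set of $n \geq 2$ points of $S$, and put $R = S \setminus P$. We write $\Mod_R$ for the mapping class group of $R$ and $\PMod_R$ for the subgroup fixing every puncture. The {\it braid group} $B_n(S)$ is the kernel of $\Mod_R \to \Mod_S$. The {\it pure braid group} $PB_n(S) = B_n(S) \cap \PMod_R$ is the fundamental group of the space $S^{[n]}$ of ordered configurations of $n$ points.

The letter $Q$ will denote any surface of negative Euler characteristic obtained from a closed connected oriented surface $\overline{Q}$ by deleting finitely many points. If $Q$ has genus $h$ and $p$ punctures, its {\it complexity} is $\xi(Q) = 3h - 3 + p$. Its Teichm\"uller space is $\T(Q)$. A subgroup of $\Mod_Q$ is {\it large} if it contains two independent pseudo-Anosov classes, and a homomorphism is {\it large} if its image is. A homomorphism is {\it Fuchsian} if its restriction to some subgroup of finite index factors through a Fuchsian group.

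Irmak, Ivanov and McCarthy \cite{iim} showed that automorphisms of $B_n(S)$ and $PB_n(S)$ come from homeomorphisms of $R$ when $n \geq 3$. In the analogy with lattices, this corresponds to Mostow rigidity. The subject of this paper is the counterpart of Margulis superrigidity, in which the target is arbitrary and the conclusion is that a homomorphism extends to the ambient group.

\begin{firstthm}
Let $g \geq 2$ and $n \geq 2$. Let $G$ be a subgroup of finite index in $B_n(S)$. Let $\rho : G \to \Mod_Q$ be a large homomorphism which is not Fuchsian. Then there are a subgroup $\Gamma$ of finite index in $\Mod_R$ and a homomorphism $\Gamma \to \Mod_Q$ which agrees with $\rho$ on a subgroup of finite index in $G$. If $g \geq 3$, this homomorphism admits an equivariant holomorphic or antiholomorphic map $\T(R) \to \T(Q)$.
\end{firstthm}

The standard examples go back to Kodaira, Atiyah and Parshin. Let $f : \overline{Q} \to S$ be a branched covering whose branch values lie in $P$ and which sends the punctures of $Q$ into $P$. We allow $f$ to reverse orientation. We say that $\rho$ is {\it induced by $f$} if, for every $\beta$ in some subgroup of finite index, $\rho(\beta)$ is represented by a lift through $f$ of a representative of $\beta$.

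Call $\rho$ {\it nondegenerate} if $S$ contains disjoint one-holed tori $E_1$ and $E_2$, with boundaries in $R$, such that for each $i$ the elements of $G$ supported in $E_i$ have an image which is not virtually abelian. Injective homomorphisms are nondegenerate, since dragging a puncture around a one-holed torus gives a free group of rank two.

\begin{secondthm}
Let $g \geq 8$ and $n \geq 2$. Let $G$ be a subgroup of finite index in $B_n(S)$. Then every large nondegenerate homomorphism $G \to \Mod_Q$ is induced by a branched covering $\overline{Q} \to S$.
\end{secondthm}

For embeddings, no assumption on the image is needed.

\begin{thirdthm}
Let $g \geq 2$ and $n \geq 2$. Let $G$ be a subgroup of finite index in $B_n(S)$, and let $\rho : G \to \Mod_Q$ be injective.
\begin{itemize}
\item[(i)] We have $\xi(Q) \geq 3g - 3 + n$. If equality holds, then $\rho$ is conjugation by a homeomorphism $R \to Q$.
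\item[(ii)] If $g \geq 8$, then a subgroup $G_0$ of finite index in $G$ preserves a system of circles on $Q$ and a component $W$ of its complement, such that $G_0 \to \Mod_W$ is injective and is induced by a branched covering $\overline{W} \to S$.
\end{itemize}
\end{thirdthm}

The case $Q = R$ of Theorem 3(i) contains the theorems of \cite{iim} in genus at least $2$, and the theorems of Kida and Yamagata on commensurators and on the co-Hopfian property \cite{ky1}, \cite{ky2}. Chen \cite{c} classified surjections between pure braid groups of a given surface. De Pool, Huxford, Minahan and Schillewaert \cite{dhms} classified irreducible homomorphisms between classical braid groups. In all of these results the target is again a braid group. For homomorphisms and holomorphic maps between mapping class groups and moduli spaces, the classifications in \cite{as} and \cite{ds} concern the whole group and bound the genus of the target in terms of that of the source. Benirschke and Serv\'an \cite{bs} allow any target, but assume that the map of Teichm\"uller spaces is isometric.

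The Fuchsian alternative in Theorem 1 cannot be omitted. Forgetting all strings but one maps $PB_n(S)$ onto $\pi_1(S)$, and hence onto a nonabelian free group, which may be sent into $\Mod_Q$ at will. Theorem 2 is less complete than Theorem 1. We do not determine whether it holds for $2 \leq g \leq 7$, or whether ``nondegenerate'' can be weakened to ``not Fuchsian''.

The proof of Theorem 1 uses the automorphisms of the braid group as a tool. A theorem of Daskalopoulos and Mese \cite{dm} on harmonic maps leads to the conclusion that $\rho$ is the monodromy of a holomorphic family over a finite cover of a configuration space. There are only finitely many such families. A subgroup of finite index in $\Mod_R$ acts on $G$ by automorphisms and so permutes their monodromies, and $\rho$ extends to its stabilizer.

The gain is that we may now speak of the image of a twist about a nonseparating circle $b$, although this twist is not a braid. The image is a multitwist. We use Euler classes to orient its circles, and we prove that the resulting homology class is nonzero and depends only on the homology class of $b$. This places the cohomology of $S$ inside that of $\overline{Q}$. The Schwarz lemma then becomes an equality on squares of abelian differentials, and the covering is read off from this equality.

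Several ingredients are adapted from earlier work. Harmonic maps are suggested as an approach to homomorphisms of mapping class groups in \cite{als}. The factorization of maps of rank two follows Jost and Yau \cite{jy} and Carlson and Toledo \cite{ct}. The treatment of twists follows Bridson \cite{br}. Euler classes of handle-pushing subgroups are used in the spirit of Mess and of Chen and Salter \cite{cs}. The last step is a variant of the arguments of Royden \cite{ro} and Markovic \cite{ma}, and of their use in \cite{bs}.

The paper is arranged as follows. Section \ref{sec:preliminaries} collects standard facts. Sections \ref{sec:twists}--\ref{sec:extension} construct the extension. In Sections \ref{sec:pinching} and \ref{sec:orienting} we study and orient the images of twists. Section \ref{sec:homology} produces the map on cohomology, and Section \ref{sec:covering} produces the covering. The three theorems are deduced in Section \ref{sec:mainresults}.

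\section{Preliminaries}
\label{sec:preliminaries}

Circles are essential and nonperipheral, and are taken up to isotopy. The twist about $c$ is $t_c$. The identity counts as a multitwist. A subgroup is {\it irreducible} if it preserves no nonempty system of circles.

Let $\Mod_Q[3]$ be the kernel of the action on $H_1(Q;\Z/3)$. We call its subgroups {\it neat}. The following facts are found in \cite{i} and \cite{blm}.
\begin{itemize}
\item[(N1)] A neat group is torsion free and fixes each puncture. Each of its elements is a multitwist or has a pseudo-Anosov component. If the group preserves a system of circles, then it preserves each circle, each side of it, and each complementary component $W$. Moreover, its image in $\PMod_W$ is torsion free.
\item[(N2)] A torsion free irreducible group is cyclic or large. A large group has finite centralizer. Its subgroups of finite index and its infinite normal subgroups are large.
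\item[(N3)] Solvable subgroups of $\Mod_Q$ are virtually abelian. The maximal rank of an abelian subgroup is $\xi(Q)$.
\end{itemize}
Here complementary components are regarded as punctured surfaces. Cutting along a maximal invariant system, we see that a nonabelian neat group contains an element with a pseudo-Anosov component. By (N2), $B_n(S)$ is a large subgroup of $\Mod_R$.

If $\Gamma$ is neat and of finite index in $\Mod_R$, then $\T(R)/\Gamma$ is a smooth quasi-projective variety with fundamental group $\Gamma$. It carries a universal family of pointed curves.

For a puncture $y$ of a surface $Y$, let $e(y) \in H^2(\PMod_Y;\R)$ be the Euler class of the tangent plane at $y$. Let $\sigma$ be a system of circles on $R$. The classes in $\PMod_R$ which preserve each circle of $\sigma$ and its sides form a central extension
\begin{equation}
\label{eq:extension}
1 \to \Z^\sigma \to \mathrm{Stab}(\sigma) \to \prod_Y \PMod_Y \to 1,
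\end{equation}
where $Y$ runs over the components of $R \setminus \sigma$. The two sides $c^+$, $c^-$ of a circle $c \in \sigma$ are punctures of these components. Up to a universal sign, the $c$-coordinate of the class of this extension is $e(c^+) + e(c^-)$.

\begin{prop}
\label{prop:independent}
Let $Y$ have genus at least $2$ and punctures $y_1, \dots, y_r$. Then the classes $e(y_i)$ are linearly independent on every subgroup of finite index in $PB_r(\overline{Y})$.
\end{prop}

\begin{proof}
By transfer, it suffices to consider $PB_r(\overline{Y})$ itself. Its classifying space is $\overline{Y}^{[r]}$, on which $e(y_i)$ is a nonzero multiple of the orientation class of the $i$-th factor. The kernel of $H^2(\overline{Y}^r) \to H^2(\overline{Y}^{[r]})$ is spanned by the classes of the diagonals. The diagonal $\{y_i = y_j\}$ has a nonzero component in the K\"unneth summand $H^1 \otimes H^1$ indexed by $\{i,j\}$, and no other diagonal does. So the kernel meets the span of the orientation classes trivially.
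\end{proof}

\section{images of twists}
\label{sec:twists}

In this section, we show that certain twists must be sent to multitwists.

\begin{prop}
\label{prop:twists}
Let $U$ be a neat subgroup of $\Mod_R$, and let $c$ be a circle on $R$. Suppose that one of the following holds:
\begin{itemize}
\item[(i)] $U$ has finite index in $B_n(S)$ and $c$ bounds a disc in $S$;
\item[(ii)] $U$ has finite index in $\Mod_R$ and $g \geq 3$.
\end{itemize}
Then every homomorphism $\rho : U \to \Mod_Q[3]$ sends the powers of $t_c$ which lie in $U$ to multitwists.
\end{prop}

\begin{proof}
Let $t$ generate $U \cap \langle t_c \rangle$, and let $U_c$ be the stabilizer of $c$. Suppose that $\rho(t)$ has a pseudo-Anosov component. The group $\rho(U_c)$ commutes with $\rho(t)$, so it rescales the unstable foliation of this component. The logarithm of the scaling factor is a homomorphism $U_c \to \R$ which does not vanish on $t$. Hence the real class of the central extension $U_c \to U_c/\langle t \rangle$ is zero.

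This class is a nonzero multiple of $e(c^+) + e(c^-)$. In both cases, $R \setminus c$ has a component $Y$ of genus at least $2$, and $U_c/\langle t \rangle$ contains a subgroup of finite index in the pure braid group of $Y$. This contradicts Proposition \ref{prop:independent}.
\end{proof}

\section{holomorphic families and Fuchsian quotients}
\label{sec:dichotomy}

In this section, we prove a dichotomy for quasi-projective varieties. Let $\overline{\T}(Q)$ be the Weil--Petersson completion of $\T(Q)$. It is a complete CAT(0) space. A group of multitwists about a system of circles fixes the stratum in which these circles are pinched.

\begin{thm}[Daskalopoulos--Mese]
\label{thm:dm}
Let $B$ be a complete K\"ahler manifold of finite volume with finitely generated fundamental group. Let $\rho : \pi_1(B) \to \Mod_Q$ be large. Suppose that there is an equivariant map $\widetilde{B} \to \overline{\T}(Q)$ of finite energy. Then there is an equivariant pluriharmonic map $u : \widetilde{B} \to \T(Q)$ of finite energy, for which the curvature term in Siu's Bochner formula vanishes. If $u$ has real rank at least $3$ at some point, then $u$ is holomorphic or antiholomorphic.
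\end{thm}

This is Theorem 1.2 of \cite{dm}, together with the existence statement which follows it there and rests on \cite{dw}. That theorem places the image of $u$ in a single stratum. Since $\rho$ is large, this stratum is $\T(Q)$.

\begin{prop}
\label{prop:dichotomy}
Let $B$ be the complement of a simple normal crossing divisor in a smooth connected projective variety $\overline{B}$. Let $\rho : \pi_1(B) \to \Mod_Q[3]$ be a large homomorphism which sends the meridians of the divisor to multitwists. If $\rho$ is not Fuchsian, then there is an equivariant holomorphic or antiholomorphic map $\widetilde{B} \to \T(Q)$.
\end{prop}

\begin{proof}
Since $\rho$ is large and not Fuchsian, $\dim B \geq 2$. Give $B$ a K\"ahler metric of Poincar\'e type. It is complete, has finite volume, and dominates a smooth metric on $\overline{B}$.

{\it A map of finite energy.} Cover $\overline{B}$ by finitely many polydiscs $U_i$ adapted to the divisor. The group $\rho(\pi_1(U_i \cap B))$ is generated by commuting multitwists, so it fixes a point of $\overline{\T}(Q)$. This gives a locally constant equivariant map $u_i$ over $U_i \cap B$. A divisor does not locally disconnect $\overline{B}$, so $d(u_i,u_j)$ extends to a locally constant function on $U_i \cap U_j$. Take the barycenter of the $u_i$, with weights given by a smooth partition of unity on $\overline{B}$. The distances involved are bounded, so the result is Lipschitz for a smooth metric on $\overline{B}$. It therefore has finite energy.

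Let $u$ be the map given by Theorem \ref{thm:dm}. It is real analytic. We assume that its rank is everywhere at most $2$ and derive a contradiction. If the rank is everywhere at most $1$, then the image lies in a geodesic \cite{sa}, which is impossible for a large $\rho$. So the open set $B_2 \subset B$ of points of rank $2$ is nonempty.

{\it The fibers are algebraic.} Let $\alpha$ and $\beta$ be the components of types $(1,0)$ and $(0,1)$ of the restriction of $du$ to $T^{1,0}B$. The Weil--Petersson curvature is strongly negative \cite{sch}. Hence the vanishing of Siu's term \cite{si} means that
\[
\alpha(w) \otimes \beta(w') = \alpha(w') \otimes \beta(w) \quad \text{for all } w, w'.
\]
Thus $\alpha = 0$, or $\beta = 0$, or both have rank one and the same kernel. In each case, the kernel of $du$ at a point of $B_2$ is a complex hyperplane.

Let $v : B \to \T(Q)/\Mod_Q[3]$ be the induced map, and let $\mathcal{H}^2$ be two-dimensional Hausdorff measure. The set $B \setminus B_2$ is a countable union of analytic submanifolds on which $v$ has constant rank at most one, so its image is $\mathcal{H}^2$-null. The set $v(B_2)$ is rectifiable and has positive measure. By the coarea formula,
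\[
\int \mathrm{vol}\big(v^{-1}(y) \cap B_2\big)\, d\mathcal{H}^2(y) \leq \int_B |dv|^2 < \infty .
\]
So, for uncountably many $y$, the fiber $v^{-1}(y)$ is a nonempty closed smooth complex hypersurface of $B$ of finite volume. Its closure in $\overline{B}$ is analytic by Bishop's theorem \cite{bi}, hence algebraic. Choose a component $D_y$ of each such fiber. The $D_y$ are pairwise disjoint, and $\rho$ is trivial on $\pi_1(D_y)$.

{\it The fibration.} Uncountably many of the closures $\overline{D}_y$ have the same Hilbert polynomial. So the Hilbert scheme contains an irreducible locally closed subvariety $H$ of positive dimension in which these closures are dense. Shrinking $H$, we may assume that all of its members are reduced, irreducible, and meet $B$. Let $I \subset B \times H$ be the incidence variety.

We claim that distinct members of $H$ are disjoint in $B$. Since $B$ is smooth, every component of $I \times_B I$ has dimension at least $2 \dim H + \dim B - 2$. The fiber over a pair of distinct members has dimension at most $\dim B - 2$. So a component not lying over the diagonal would dominate $H \times H$. This is impossible, because disjoint pairs are dense.

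Thus $I \to B$ is injective. It follows that $\dim H = 1$, and that the members of $H$ are the general fibers of a rational map from $B$ to a smooth projective curve. A point of indeterminacy would lie on every general fiber, so this map is a morphism. Its general fiber is connected, and some $D_y$ is a general fiber. The quotient of $\pi_1(B)$ by the image of $\pi_1(D_y)$ is then the orbifold fundamental group of the image curve. Hence $\rho$ factors through this group, which is Fuchsian because $\rho$ is large. This is a contradiction.
\end{proof}

\section{extension to the mapping class group}
\label{sec:extension}

Throughout this section, $G$ is a neat subgroup of finite index in $B_n(S)$ which is normal in $\Mod_R$. Since $B_n(S)$ is finitely generated, each of its subgroups of finite index contains such a group. Let $\mathcal{R}$ be the set of large homomorphisms $G \to \Mod_Q[3]$ which are not Fuchsian, taken up to conjugation in $\Mod_Q$.

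\begin{prop}
\label{prop:finite}
The set $\mathcal{R}$ is finite.
\end{prop}

\begin{proof}
Choose a complex structure $X$ on $S$. Let $B$ be the finite cover of $X^{[n]}$ with fundamental group $G$, and compactify it as in Proposition \ref{prop:dichotomy}. By stable reduction, a power of each meridian is a product of twists about the vanishing circles of a degeneration of pointed curves. The underlying curve $X$ is constant, so these circles bound discs in $S$. By Proposition \ref{prop:twists} and (N1), every element of $\mathcal{R}$ sends the meridians to multitwists. By Proposition \ref{prop:dichotomy}, it is the monodromy of a holomorphic family over $B$, for one of the two orientations of $Q$.

By the Lefschetz theorem, there is a smooth algebraic curve $L \subset B$ such that $\pi_1(L) \to G$ is onto. The restrictions of our families to $L$ have infinite monodromy, so they are not locally trivial. By \cite{is}, there are only finitely many holomorphic families of Riemann surfaces of a given finite type over $L$ which are not locally trivial.
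\end{proof}

\begin{prop}
\label{prop:extension}
Let $\rho$ represent an element of $\mathcal{R}$. Then $\rho$ extends to a homomorphism $\Gamma \to \Mod_Q[3]$, where $\Gamma \supset G$ is neat and of finite index in $\Mod_R$. If $g \geq 3$, the extension admits an equivariant holomorphic or antiholomorphic map $\T(R) \to \T(Q)$.
\end{prop}

\begin{proof}
Consider the group
\[
E = \{ (\phi,\psi) \in \Mod_R \times \Mod_Q : \rho(\phi\beta\phi^{-1}) = \psi\rho(\beta)\psi^{-1} \text{ for all } \beta \in G \}.
\]
Its first projection is the stabilizer of $\rho$ for the action of $\Mod_R$ on $\mathcal{R}$. By Proposition \ref{prop:finite}, this stabilizer has finite index. The same is then true of the first projection $\Gamma$ of
\[
E' = E \cap (\Mod_R[3] \times \Mod_Q[3]).
\]
If $(1,\psi) \in E'$, then $\psi$ centralizes a large group and lies in a torsion free group, so $\psi = 1$. Hence $E'$ is the graph of a homomorphism on $\Gamma$. It contains the graph of $\rho$.

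The extension is large and is not Fuchsian, since its restriction to $G$ has these properties. In a compactification of $\T(R)/\Gamma$, each meridian has a power which is a multitwist. So the last assertion follows from Propositions \ref{prop:twists} and \ref{prop:dichotomy}.
\end{proof}

\section{pinching circles}
\label{sec:pinching}

In Sections \ref{sec:pinching}--\ref{sec:covering} we fix the following data. The genus $g$ is at least $8$. The group $\Gamma$ is neat and of finite index in $\Mod_R$. We are given a homomorphism $\rho : \Gamma \to \Mod_Q[3]$ and an equivariant holomorphic map $F : \T(R) \to \T(Q)$.

Put $M = \T(R)/\Gamma$. The induced map $M \to \T(Q)/\Mod_Q[3]$ is algebraic on every algebraic curve by \cite{im}, and hence is algebraic \cite{jk}. So we have an algebraic family of pointed curves over $M$ with monodromy $\rho$.

By Proposition \ref{prop:twists}, each circle $c$ on $R$ determines a system of circles $A(c)$ on $Q$, possibly empty, and nonzero rational numbers $k(a,c)$, such that
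\[
\rho(t_c^m) = \prod_{a \in A(c)} t_a^{\,m\,k(a,c)} \qquad \text{whenever } t_c^m \in \Gamma .
\]
Put $k(a,c) = 0$ for $a \notin A(c)$. If $\sigma$ is a system of circles, then the union $A(\sigma)$ of the $A(c)$, $c \in \sigma$, is a system of circles, because the corresponding multitwists commute. It is preserved by the stabilizer $\Gamma_\sigma$ of $\sigma$.

\begin{prop}
\label{prop:boundary}
The numbers $k(a,c)$, $a \in A(c)$, are positive. For each component $W$ of $Q \setminus A(\sigma)$, the image of $\Gamma_\sigma$ in $\PMod_W$ is trivial or irreducible.
\end{prop}

\begin{proof}
Blow up the stratum of $\sigma$ in the Deligne--Mumford compactification, normalize in $M$, and discard a proper closed subset. We obtain a smooth variety with a smooth connected divisor $D$, whose complement lies in $M$. The fundamental group of a punctured neighborhood of $D$ maps onto $\Gamma_\sigma$, and the meridian maps to a positive power of $\prod_{c \in \sigma} t_c$.

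After a finite base change and a further shrinking of $D$, our family extends across $D$ as a family of stable curves. This replaces $\Gamma_\sigma$ by a subgroup of finite index. By the Picard--Lefschetz formula, the meridian acts by a product of positive powers of the twists about all of the vanishing circles. Taking $\sigma = \{c\}$ proves the first assertion. For general $\sigma$, it follows that the vanishing circles are exactly those of $A(\sigma)$.

The action on $W$ is therefore the monodromy of an algebraic family of pointed curves over $D$, formed by components of the normalized fibers. If this family is isotrivial, its monodromy is finite, and the image of $\Gamma_\sigma$ is trivial by (N1). Otherwise the monodromy is irreducible. Indeed, this holds for every nonconstant holomorphic map from an irreducible quasi-projective variety to a moduli space of curves (\cite{ds}, Theorem 1.2).
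\end{proof}

For a component $Y$ of $R \setminus \sigma$, let $\Gamma_Y$ be the group of elements of $\Gamma$ supported in $Y$. These groups commute with each other, and together they generate a subgroup of finite index in $\Gamma_\sigma$. We say that a component $W$ of $Q \setminus A(\sigma)$ {\it belongs to} $Y$ if the image of $\Gamma_Y$ in $\PMod_W$ is large. By Proposition \ref{prop:boundary}, (N1) and (N2), exactly one of the following holds for each $W$:
\begin{itemize}
\item[(a)] $W$ belongs to a unique $Y$, and $\Gamma_{Y'}$ acts trivially on $W$ for all $Y' \neq Y$;
\item[(b)] the image of $\Gamma_\sigma$ in $\PMod_W$ is trivial or infinite cyclic.
\end{itemize}

\begin{prop}
\label{prop:sides}
Let $Y$ be a component of $R \setminus \sigma$ of genus at least $2$. Let $c \in \sigma$ be adjacent to $Y$, and let $a \in A(c)$. Then one of the two sides of $a$ lies in a component of $Q \setminus A(\sigma)$ which belongs to $Y$.
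\end{prop}

\begin{proof}
Let $\overline{\Gamma}_\sigma$ be the quotient of $\Gamma_\sigma$ by its multitwists about $\sigma$. The homomorphism $\rho$ sends these to multitwists about $A(\sigma)$. It thus maps the extension $\Gamma_\sigma \to \overline{\Gamma}_\sigma$ to the extension \eqref{eq:extension} for $A(\sigma)$. Comparing the classes of the two extensions gives
\[
e(a^+) + e(a^-) = \sum_{c' \in \sigma} k(a,c') \big( e(c'^+) + e(c'^-) \big)
\]
in $H^2(\overline{\Gamma}_\sigma;\R)$.

Restrict this equation to the image of $\Gamma_Y$, which has finite index in $\PMod_Y$. The right side becomes a nontrivial combination of the classes of the punctures of $Y$. It is nonzero by Proposition \ref{prop:independent}. So one of $e(a^+)$, $e(a^-)$ has nonzero restriction. The action of $\Gamma_Y$ on the corresponding component is then neither trivial nor cyclic, and this component belongs to $Y$.
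\end{proof}

\section{orienting the images of twists}
\label{sec:orienting}

In this section, we attach a homology class on $\overline{Q}$ to each primitive homology class on $S$.

Let $b$ be an oriented circle on $R$ which does not separate $S$. A {\it partner} of $b$ is a circle $b'$, disjoint from $b$, such that $b \cup b'$ divides $S$ into two components of genus at least $2$. Orient $b'$ so that it is homologous to $b$ in $S$. Let $Y$ be the component to the left of $b$, and let $Z$ be the other. Then $Y$ lies to the right of $b'$.

By Proposition \ref{prop:sides}, each circle of $A(b) \cup A(b')$ has one side belonging to $Y$ and one side belonging to $Z$. We orient each circle of $A(b)$ so that the side belonging to $Y$ is on its left.

\begin{prop}
\label{prop:orientation}
The orientation of $A(b)$ does not depend on the partner $b'$.
\end{prop}

\begin{proof}
Suppose first that $b'$ and $b''$ are distinct disjoint partners of $b$. The system $\sigma = \{b,b',b''\}$ has three complementary components. The components $Y_0$ and $Z_0$ to the left and to the right of $b$ have genus at least $2$. So, with respect to $\sigma$, each $a \in A(b)$ has a side belonging to $Y_0$. The group $\Gamma_{Y_0}$ acts nontrivially on the component of $Q \setminus A(\sigma)$ on this side. It therefore acts nontrivially on the larger components obtained by using only $\{b,b'\}$ or only $\{b,b''\}$. By (a), this side is the left side of $a$ for both partners.

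It remains to connect any two partners by a chain of partners in which consecutive terms are disjoint. We use the method of \cite{p}. The surface $R_b = R \setminus b$ has a puncture $\ell$ corresponding to the left side of $b$. Call a partner {\it small} if it cuts off a subsurface of $R_b$ of genus $2$ whose only puncture is $\ell$. Every partner is equal to or disjoint from a small one, and $\PMod_{R_b}$ is transitive on the small ones.

Fix a small partner $b'$ cutting off $Y$. Choose $V \supset Y$ of genus $3$, with one boundary circle and with $\ell$ as its only puncture. Then $\partial V$ is a partner. The standard generators \cite{fm} show that $\PMod_{R_b}$ is generated by classes supported in $V$ and classes supported outside $Y$. Each such class takes $b'$ to a partner disjoint from $\partial V$. Hence all small partners are connected to $b'$.
\end{proof}

From now on, $A(b)$ carries this orientation. Let $Q_Y$ be the union of the closures in $\overline{Q}$ of those components of $Q \setminus (A(b) \cup A(b'))$ which belong to $Y$.

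\begin{prop}
\label{prop:bounding}
If $b'$ is a partner of $b$, then $\partial Q_Y = A(b) - A(b')$ as oriented $1$-cycles.
\end{prop}

\begin{proof}
The genera of $Y$ and $Z$ add up to $g - 1 \geq 7$. So one of them can be cut, along a circle $b''$ homologous to $b$, into two parts of genus at least $2$. The complement of $\{b,b',b''\}$ then has three components of genus at least $2$, each adjacent to $b$ or to $b'$. By Proposition \ref{prop:sides}, a circle common to $A(b)$ and $A(b')$ would need three sides. So there is no such circle.

Now $Q_Y$ lies on the left of each circle of $A(b)$ and not on its right. Since $b$ is a partner of $b'$ and $Z$ is to the left of $b'$, the opposite holds for each circle of $A(b')$.
\end{proof}

\begin{prop}
\label{prop:class}
The class of $A(b)$ in $H_1(\overline{Q};\R)$ depends only on the class $x$ of $b$ in $H_1(S;\Z)$. Denoting it by $u(x)$, we have $u(\phi x) = \rho(\phi) u(x)$ for all $\phi \in \Gamma$.
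\end{prop}

\begin{proof}
Any two oriented circles on $S$ in the class $x$ are joined by a chain of circles in this class, with consecutive terms disjoint (\cite{p}, \cite{hm}). The same holds on $R$, since an isotopy on $S$ can be divided into steps which cross one puncture at a time.

So let $b$ and $b'$ be disjoint and homologous. If they are partners, we apply Proposition \ref{prop:bounding}. If not, one of their complementary components has genus at least $6$, and it contains a common partner of $b$ and $b'$. Equivariance is clear from the construction.
\end{proof}

\section{detecting homology}
\label{sec:homology}

In this section and the next, we assume in addition that the restriction of $\rho$ to $\Gamma \cap B_n(S)$ is nondegenerate.

\begin{prop}
\label{prop:nonzero}
There is a primitive class $x$ with $u(x) \neq 0$.
\end{prop}

\begin{proof}
Let $E_1$ and $E_2$ be the given tori, and let $K_i$ be the group of elements of $\Gamma$ supported in $E_i$. By (N3), the commutator subgroup of $\rho(K_i)$ is not abelian. So there is an element $\phi_i \in [K_i,K_i]$ such that $\rho(\phi_i)$ has a pseudo-Anosov component. Fix a complete hyperbolic metric of finite area on $Q$, and represent circles by geodesics. Choose a point $q_i$ on the unstable geodesic lamination of this component.

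Choose a subsurface $D \supset E_1$ of genus $2$, with one boundary circle, disjoint from $E_2$. Choose an oriented nonseparating circle $b_0$ disjoint from $D \cup E_2$, and let $x$ be its class. Given $b_j$, join its left side to $\partial D$ by an arc in $R$ whose interior avoids $b_j \cup D \cup E_2$. Let $b_{j+1}$ be the band sum of $b_j$ and $\partial D$ along this arc, pushed off both. Then $b_{j+1}$ is a partner of $b_j$. The component $Y_j$ to the left of $b_j$ contains $E_1$, and the other component $Z_j$ contains $E_2$.

The class $\rho(\phi_i)$ preserves $A(b_j) \cup A(b_{j+1})$. So $q_i$ lies in a complementary component on which $\phi_i$ acts nontrivially. Since $\phi_i$ is a product of commutators, this component is of type (a). It belongs to $Y_j$ for $i = 1$ and to $Z_j$ for $i = 2$. Thus
\[
q_1 \in Q_{Y_j}, \qquad q_2 \notin Q_{Y_j} \qquad \text{for all } j.
\]

Suppose that $u(x) = 0$. Then each $A(b_j)$ bounds a $2$-chain, which we regard as a locally constant function $h_j$ on $\overline{Q} \setminus A(b_j)$. This function jumps by $1$ across each circle, and there are at most $\xi(Q)$ circles. So $\delta_j = h_j(q_1) - h_j(q_2)$ satisfies $|\delta_j| \leq \xi(Q)$. By Proposition \ref{prop:bounding}, $h_j - h_{j+1}$ differs from the characteristic function of $Q_{Y_j}$ by a constant. Hence $\delta_j - \delta_{j+1} = 1$ for all $j$, which is a contradiction.
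\end{proof}

\begin{prop}
\label{prop:hodge}
After replacing $\Gamma$ by a subgroup of finite index, there is an equivariant linear map $J : H^1(S;\R) \to H^1(\overline{Q};\R)$ which preserves the intersection forms. For every $\tau \in \T(R)$, it takes classes of holomorphic forms at $\tau$ to classes of holomorphic forms at $F(\tau)$.
\end{prop}

\begin{proof}
Let $V \subset H_1(\overline{Q};\R)$ be the span of the classes $u(x)$. By Proposition \ref{prop:class}, $\Gamma$ acts on $V$ through its image in $\mathrm{Sp}(2g,\Z)$, which has finite index. By superrigidity \cite{bms}, we may shrink $\Gamma$ so that this action extends to an algebraic representation of $\mathrm{Sp}(2g,\R)$.

Choose $x = [b]$ with $u(x) \neq 0$. By Zariski density, $u(x)$ is fixed by the stabilizer of $x$ in $\mathrm{Sp}(2g,\R)$. The irreducible representations which have a nonzero vector fixed by this stabilizer are the symmetric powers $\mathrm{Sym}^k H_1(S;\R)$. Let $t \in \Gamma$ be a positive power of $t_b$. It acts on $H_1(\overline{Q};\R)$ as a multitwist, so $(t-1)^2 = 0$ there. Hence only $k = 0$ and $k = 1$ can contribute to $u(x)$.

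Since the numbers $k(a,b)$ are positive, the image of $t - 1$ is the span of the classes of the circles of $A(b)$. In particular it contains $u(x)$. The $\Gamma$-module $H_1(\overline{Q};\R)$ is semisimple \cite{de}, so this image contains no nonzero invariant vector. Therefore $k = 1$ occurs. By Poincar\'e duality, we obtain a nonzero equivariant map $J$.

By the theorem of the fixed part \cite{de}, the Hodge components of $J$ are again constant and equivariant. The component of type $(1,-1)$ annihilates $H^{1,0}$. It is therefore zero, since $H^1(S;\C)$ is irreducible. The same holds for type $(-1,1)$. So $J$ preserves Hodge types. By irreducibility, $J$ multiplies the intersection form by a constant. This constant is positive because $J$ preserves types, and we rescale $J$ to make it $1$.
\end{proof}

\section{recovering the covering}
\label{sec:covering}

Fix $\tau \in \T(R)$. Let $(X,P)$ and $(C,P')$ be the closed Riemann surfaces with marked points determined by $\tau$ and $F(\tau)$. The cotangent space at $\tau$ is the space $\mathcal{Q}(X,P)$ of meromorphic quadratic differentials whose poles are simple and lie in $P$, with the $L^1$ norm. Let
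\[
\Phi : \mathcal{Q}(C,P') \to \mathcal{Q}(X,P)
\]
be the transpose of $dF$. The Teichm\"uller metric is the Kobayashi metric \cite{ro}, so $\|\Phi\| \leq 1$. If $\omega$ is a holomorphic $1$-form on $X$, then $J\omega$ is a holomorphic $1$-form on $C$.

\begin{prop}
\label{prop:schwarz}
Let $\omega \neq 0$ and $\eta = J\omega$. Then $\Phi(\eta^2) = \omega^2$, and
\begin{equation}
\label{eq:schwarz}
\int_C q\, \frac{\overline{\eta}}{\eta} = \int_X \Phi(q)\, \frac{\overline{\omega}}{\omega}
\qquad \text{for all } q \in \mathcal{Q}(C,P').
\end{equation}
\end{prop}

\begin{proof}
Extend $\omega$ to a holomorphic family of forms $\omega_s$ over a disc in $\T(R)$ with tangent vector $\mu$. By Rauch's formula, the intersection number of $\frac{d}{ds}[\omega_s]$ with $[\omega]$ is a universal nonzero multiple of $\int \mu\,\omega^2$. Apply the same formula to the family $J\omega_s$. Since $J$ preserves intersection numbers, $\int dF(\mu)\,\eta^2 = \int \mu\,\omega^2$ for all $\mu$. That is, $\Phi(\eta^2) = \omega^2$.

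For the same reason, $\|\eta^2\| = \|\omega^2\|$. So the right side of \eqref{eq:schwarz} is a functional of norm at most $1$ which takes the value $\|\eta^2\|$ at $\eta^2$. The $L^1$ norm is differentiable at $\eta^2$, so there is only one such functional. It is the left side.
\end{proof}

\begin{prop}
\label{prop:map}
Suppose that $X$ is not hyperelliptic. Then the linear system $J H^{1,0}(X)$ maps $C$ onto the canonical model of $X$. The resulting holomorphic map $f : C \to X$ is unbranched over $X \setminus P$, and $f(P') \subset P$.
\end{prop}

\begin{proof}
Choose a basis $\omega_0, \dots, \omega_{g-1}$ of holomorphic forms on $X$, and put $\eta_i = J\omega_i$. Away from finite sets, define maps $\kappa = (\omega_i/\omega_0)_{i \geq 1}$ and $\gamma = (\eta_i/\eta_0)_{i \geq 1}$ from $X$ and $C$ to $\C^{g-1}$. For $q \in \mathcal{Q}(C,P')$, consider the finite complex measure
\[
\nu_q = \gamma_*\Big( q\,\frac{\overline{\eta}_0}{\eta_0} \Big) - \kappa_*\Big( \Phi(q)\,\frac{\overline{\omega}_0}{\omega_0} \Big).
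\]
Let $\ell$ be a nonzero linear form on $\C^{g-1}$. Apply \eqref{eq:schwarz} to the forms $\omega = (\zeta - \ell \circ \kappa)\,\omega_0$, $\zeta \in \C$. We find that the convolution of $\ell_*\nu_q$ with the function $\overline{w}/w$ vanishes. As distributions, $\partial_{\overline{w}}^2 (\overline{w}/w) = \pi \delta_0$. Hence $\ell_*\nu_q = 0$. Since $\ell$ is arbitrary, the Fourier transform of $\nu_q$ is zero, and so $\nu_q = 0$.

Taking $q = \eta_0^2$ gives $\gamma_*|\eta_0|^2 = \kappa_*|\omega_0|^2$. So the image of $\gamma$ lies in the canonical curve, and $f = \kappa^{-1} \circ \gamma$ extends to a nonconstant holomorphic map. There is a meromorphic function $\theta$ on $C$ with $\eta_i = \theta f^*\omega_i$ for all $i$.

Let $h$ be the genus of $C$. Then $\deg f \leq (h-1)/(g-1) < 2h - 2$. By the Riemann--Roch theorem, the restriction of a holomorphic quadratic differential to a fiber $f^*y$, counted with multiplicities, can be prescribed arbitrarily. The same holds if we allow a simple pole at a given point.

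Let $\theta_i$ and $q_i$ be the pullbacks of $\theta$ and $q$ under the local inverses of $f$ near a general point of $X$. The equation $\nu_q = 0$ says that
\[
\sum_i \frac{\overline{\theta}_i}{\theta_i}\, q_i = \Phi(q).
\]
Applying $\overline{\partial}$, we get $\sum_i (\overline{\theta_i'}/\theta_i)\, q_i = 0$. The values of the $q_i$ at a point are arbitrary, so $\theta$ is constant. Thus $\Phi$ is a nonzero multiple of the trace $f_*$. In particular, $f_*q$ has no poles outside $P$.

Let $y \in X \setminus P$, and let $z \in f^{-1}(y)$ have local degree $m$. Suppose that $m \geq 2$ or that $z \in P'$. Then there is a $q \in \mathcal{Q}(C,P')$ of order exactly $m - 2$ at $z$, and of order at least $m' - 1$ at each other point of the fiber, where $m'$ is the local degree at that point. Under $w \mapsto w^m$, the trace of $w^k dw^2$ has a simple pole for $k = m-2$ and is holomorphic for $k \geq m-1$. So $f_*q$ has a pole at $y$, which is a contradiction.
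\end{proof}

\begin{prop}
\label{prop:covering}
The homomorphism $\rho : \Gamma \to \Mod_Q$ is induced by a branched covering $\overline{Q} \to S$.
\end{prop}

\begin{proof}
Let $\mathcal{X} \to M$ and $\mathcal{C} \to M$ be the two families of closed curves. Over the nonhyperelliptic locus, the linear systems of Proposition \ref{prop:map} define a meromorphic map from $\mathcal{C}$ to $\mathcal{X}$. Its indeterminacy locus has codimension at least $2$, so it projects to a proper analytic subset of the base. Remove this subset and the hyperelliptic locus to obtain $M^\circ \subset M$. The map $\pi_1(M^\circ) \to \Gamma$ is onto.

Over $M^\circ$ we have a holomorphic map $\mathcal{C} \to \mathcal{X}$ which is the map of Proposition \ref{prop:map} on each fiber. It is a finite covering away from the marked sections of $\mathcal{X}$, and the marked sections of $\mathcal{C}$ lie over those of $\mathcal{X}$. A topological trivialization of the pointed family $\mathcal{X}$ along a path in $M^\circ$ therefore lifts to a trivialization of the pointed family $\mathcal{C}$. Applied to a loop representing $\phi \in \Gamma$, this exhibits $\rho(\phi)$ as a lift of $\phi$ through the covering over the base point.
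\end{proof}

\section{the main results}
\label{sec:mainresults}

\begin{proof}[Proof of Theorem 1]
Replace $G$ by a neat subgroup of finite index which is normal in $\Mod_R$ and has neat image. The restriction of $\rho$ is still large and is not Fuchsian. Now apply Proposition \ref{prop:extension}.
\end{proof}

\begin{proof}[Proof of Theorem 2]
Of any two commuting subgroups of a Fuchsian group, at least one is virtually abelian. Nondegeneracy passes to subgroups of finite index. Hence $\rho$ is not Fuchsian.

As in the proof of Theorem 1, we extend a restriction of $\rho$ by Proposition \ref{prop:extension}. Reversing the orientation of $Q$ if necessary, we may assume that the equivariant map is holomorphic. The assumptions of Sections \ref{sec:pinching}--\ref{sec:covering} are then satisfied, and the result follows from Proposition \ref{prop:covering}.
\end{proof}

\begin{proof}[Proof of Theorem 3]
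Choose a neat subgroup $G_0$ of finite index in $G$ with neat image. Cut $Q$ along a maximal system of circles preserved by $\rho(G_0)$. For each component $W$, let $N_W$ be the kernel of $\rho_W : G_0 \to \PMod_W$. The intersection of the groups $N_W$ embeds in a group of multitwists about the chosen system, so it is abelian.

By (N2), every nontrivial normal subgroup of $G_0$ is large in $\Mod_R$. Two such subgroups cannot commute, so they intersect nontrivially. It follows that $N_W$ is trivial for some $W$. The image of $\rho_W$ is irreducible by maximality, hence large. The homomorphism $\rho_W$ is injective, hence nondegenerate and not Fuchsian. Part (ii) now follows from Theorem 2.

By Proposition \ref{prop:extension}, after shrinking $G_0$, we can extend $\rho_W$ to a neat subgroup $\Gamma$ of finite index in $\Mod_R$ in which $G_0$ is normal. The kernel of the extension meets $G_0$ trivially, so it centralizes $G_0$ and is trivial. By (N3),
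\[
3g - 3 + n = \xi(R) \leq \xi(W) \leq \xi(Q).
\]

Suppose that equality holds. Then $W = Q$, and $\xi(R) = \xi(Q) \geq 5$. By Shackleton's theorem \cite{sh}, every embedding of a subgroup of finite index of $\Mod_R$ in $\Mod_Q$ is then conjugation by a homeomorphism $R \to Q$. Identify $Q$ with $R$ by this homeomorphism, so that $\rho$ is the identity on $G_0$.

For $\beta \in G$, the class $\beta^{-1}\rho(\beta)$ centralizes $G_0$, because $G_0$ is normal. We finish as in \cite{iim}. For each nonseparating circle $c$, the group $G_0$ contains a positive power of a bounding pair braid $t_c t_{c'}^{-1}$. So $\beta^{-1}\rho(\beta)$ preserves every nonseparating circle on $R$. Since $g \geq 2$ and $n \geq 2$, it is trivial. Hence $\rho(\beta) = \beta$ for all $\beta \in G$.
\end{proof}

\begin{thebibliography}{DHMS}

\bibitem[ALS]{als} J. Aramayona, C. J. Leininger, and J. Souto, {\it Injections of mapping class groups}, Geom. Topol. 13 (2009).

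\bibitem[AS]{as} J. Aramayona and J. Souto, {\it Homomorphisms between mapping class groups}, Geom. Topol. 16 (2012), 2285--2341.

\bibitem[BMS]{bms} H. Bass, J. Milnor, and J.-P. Serre, {\it Solution of the congruence subgroup problem for $SL_n$ ($n \geq 3$) and $Sp_{2n}$ ($n \geq 2$)}, Publ. Math. IH\'ES 33 (1967).

\bibitem[BS]{bs} F. Benirschke and C. A. Serv\'an, {\it Isometric embeddings of Teichm\"uller spaces are covering constructions}, arXiv:2305.04153.

\bibitem[BLM]{blm} J. S. Birman, A. Lubotzky, and J. McCarthy, {\it Abelian and solvable subgroups of the mapping class group}, Duke Math. J. 50 (1983), 1107--1120.

\bibitem[Bi]{bi} E. Bishop, {\it Conditions for the analyticity of certain sets}, Michigan Math. J. 11 (1964).

\bibitem[Br]{br} M. R. Bridson, {\it Semisimple actions of mapping class groups on CAT(0) spaces}, in: Geometry of Riemann Surfaces, London Math. Soc. Lecture Note Ser. 368, 2010.

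\bibitem[CT]{ct} J. A. Carlson and D. Toledo, {\it Harmonic mappings of K\"ahler manifolds to locally symmetric spaces}, Publ. Math. IH\'ES 69 (1989).

\bibitem[C]{c} L. Chen, {\it Surjective homomorphisms between surface braid groups}, arXiv:1704.05142.

\bibitem[CS]{cs} L. Chen and N. Salter, {\it The Birman exact sequence does not virtually split}, Math. Res. Lett. 28 (2021).

\bibitem[DM]{dm} G. Daskalopoulos and C. Mese, {\it Rigidity of Teichm\"uller space}, Invent. Math. 224 (2021); arXiv:1502.03367.

\bibitem[DW]{dw} G. Daskalopoulos and R. Wentworth, {\it Classification of Weil--Petersson isometries}, Amer. J. Math. 125 (2003).

\bibitem[De]{de} P. Deligne, {\it Th\'eorie de Hodge, II}, Publ. Math. IH\'ES 40 (1971).

\bibitem[DHMS]{dhms} R. De Pool, P. Huxford, D. Minahan, and J. Schillewaert, {\it Rigidity of maps between configuration spaces}, arXiv:2607.05826.

\bibitem[DS]{ds} R. De Pool and J. Souto, {\it Holomorphic maps between moduli spaces II}, arXiv:2412.01257.

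\bibitem[FM]{fm} B. Farb and D. Margalit, {\it A Primer on Mapping Class Groups}, Princeton University Press, 2012.

\bibitem[HM]{hm} A. Hatcher and D. Margalit, {\it Generating the Torelli group}, Enseign. Math. 58 (2012).

\bibitem[Im]{im} Y. Imayoshi, {\it Holomorphic families of Riemann surfaces and Teichm\"uller spaces}, in: Riemann Surfaces and Related Topics, Ann. of Math. Studies 97, 1981.

\bibitem[IS]{is} Y. Imayoshi and H. Shiga, {\it A finiteness theorem for holomorphic families of Riemann surfaces}, in: Holomorphic Functions and Moduli II, MSRI Publ. 11, 1988.

\bibitem[IIM]{iim} E. Irmak, N. V. Ivanov, and J. D. McCarthy, {\it Automorphisms of surface braid groups}, arXiv:math/0306069.

\bibitem[I]{i} N. V. Ivanov, {\it Subgroups of Teichm\"uller Modular Groups}, Transl. Math. Monographs 115, Amer. Math. Soc., 1992.

\bibitem[JK]{jk} A. Javanpeykar and R. Kucharczyk, {\it Algebraicity of analytic maps to a hyperbolic variety}, Math. Nachr. 293 (2020).

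\bibitem[JY]{jy} J. Jost and S.-T. Yau, {\it Harmonic mappings and K\"ahler manifolds}, Math. Ann. 262 (1983).

\bibitem[KY1]{ky1} Y. Kida and S. Yamagata, {\it Commensurators of surface braid groups}, arXiv:1004.2946.

\bibitem[KY2]{ky2} Y. Kida and S. Yamagata, {\it The co-Hopfian property of surface braid groups}, arXiv:1006.2599.

\bibitem[M]{ma} V. Markovic, {\it Biholomorphic maps between Teichm\"uller spaces}, Duke Math. J. 120 (2003).

\bibitem[P]{p} A. Putman, {\it A note on the connectivity of certain complexes associated to surfaces}, Enseign. Math. 54 (2008).

\bibitem[R]{ro} H. L. Royden, {\it Automorphisms and isometries of Teichm\"uller space}, in: Advances in the Theory of Riemann Surfaces, Ann. of Math. Studies 66, 1971.

\bibitem[Sa]{sa} J. H. Sampson, {\it Some properties and applications of harmonic mappings}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).

\bibitem[Sc]{sch} G. Schumacher, {\it Harmonic maps of the moduli space of compact Riemann surfaces}, Math. Ann. 275 (1986).

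\bibitem[Sh]{sh} K. J. Shackleton, {\it Combinatorial rigidity in curve complexes and mapping class groups}, Pacific J. Math. 230 (2007).

\bibitem[Si]{si} Y.-T. Siu, {\it The complex-analyticity of harmonic maps and the strong rigidity of compact K\"ahler manifolds}, Ann. of Math. 112 (1980).

\end{thebibliography}
\end{document}
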